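\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\subheading}[1]{\par\bigskip\noindent\textbf{#1.}\ }

\begin{document}

\title[Norms of singular integral operators]
{The $L^p$-norms of singular integral operators with piecewise continuous coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the $L^p$-norm of $aP+bQ$ for all complex $a,b$ and all $1<p<\infty$, where $P$ is the Riesz projection and $Q=I-P$. More generally, we find the essential norm for piecewise continuous coefficients and power weights. This solves a problem going back to Gohberg and Krupnik.
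\end{abstract}

\maketitle

\subheading{1. Introduction}
Throughout, $1<p<\infty$, $\T$ is the unit circle and $H^q$ is the Hardy space of the upper half-plane. For $\Gamma=\R$ or $\Gamma=\T$ we put
$$
Sf(x):=\frac1{\pi i}\,\mathrm{p.v.}\!\int_\Gamma\frac{f(y)}{y-x}\,dy,
\qquad P:=\frac{I+S}2,\qquad Q:=\frac{I-S}2 .
$$
We call $aP+bQ$, where $a,b\in L^\infty(\Gamma)$, a \emph{singular integral operator}. The \emph{essential norm} $\|A\|_e$ of an operator $A$ is its distance from the compact operators.

We shall use the following classical facts (see \cite{GK2}, \cite{G}). If $-1<\beta<p-1$, then $P$ and $Q$ are bounded projections in $L^p(\R,|x|^\beta dx)$. Their ranges are $x^{-\beta/p}H^p$ and its complex conjugate, where $\arg x=\pi$ for $x<0$. Similarly, $S$ is bounded in $L^p(\T,\varrho\,|d\lambda|)$ for any \emph{power weight}
\begin{equation}\label{weight}
\varrho(\lambda)=\prod_{t\in\T}|\lambda-t|^{\beta(t)},\qquad -1<\beta(t)<p-1,
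\end{equation}
with only finitely many $\beta(t)\neq0$. In this space the commutators of $S$ with continuous functions are compact.

The problem of finding the norms and essential norms of singular integral operators was initiated in 1968 by Gohberg and Krupnik \cite{GK1}, who obtained lower bounds from the essential spectra. Its history is described in \cite{GK2} and \cite{K}. For $p=2$ Hilbert space methods apply. For $p\ne2$, as far as we know, there has been no general formula even for constant $a,b$ and no weight. To recall the solved cases let us define
\begin{equation}\label{M}
M_p(a,b)^p:=\sup_{\im(w'-w)=\pi/p}
\frac{|ae^{w}+be^{-w}|^p+|ae^{w'}+be^{-w'}|^p}{|e^{w}+e^{-w}|^p+|e^{w'}+e^{-w'}|^p},
\qquad a,b\in\C .
\end{equation}
This is the lower bound given by truncations of the functions which on each half-axis are multiples of $|x|^{-1/p+i\xi}$, $\xi\in\R$.

\begin{theorem}[see \cite{Pi}, \cite{HV}, \cite{HKV}]\label{known}
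If $|a|=|b|$ or $ab=0$, then the norm of $aP+bQ$ in $L^p(\R)$ equals $M_p(a,b)$. In particular, $\|P\|=1/\sin(\pi/p)$.
\end{theorem}

Another proof for $|a|=|b|$ is given in \cite{DGZ}, and the norm of $S$ for the weight $|x|^\beta$ was found by Krupnik and Verbitsky (see \cite{K}). Recent work concerns the action of $P$ between different $L^p$-spaces \cite{FL} and the non-commutative case \cite{Lo}. The proofs of Theorem \ref{known} rest on explicit subharmonic minorants, each made for one operator. Below we treat all coefficients at once. It turns out that \eqref{M} is not the right answer in general, because three terms are needed.

We say that $(\tau_1,\tau_2,\tau_3)\in\R^3$ is \emph{triangular} if
$$
\tau_2-\tau_1<\pi,\qquad \tau_3-\tau_2<\pi,\qquad \tau_3-\tau_1>\pi .
$$
In this case the numbers
\begin{equation}\label{m}
m_1:=\sin(\tau_3-\tau_2),\quad m_2:=-\sin(\tau_3-\tau_1),\quad m_3:=\sin(\tau_2-\tau_1)
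\end{equation}
are positive and $\sum m_je^{i\tau_j}=0$. We say that signs $(\eps_1,\eps_2,\eps_3)$ are \emph{ordered} if they form one of the triples $(-,-,-)$, $(-,-,+)$, $(-,+,+)$, $(+,+,+)$.

Given continuous $\pi p$-periodic functions $h_-,h_+:\R\to\R$, we consider the functional
$$
J(\zeta):=\int_\R|\zeta(x)|^{p/2}\,h_{\sgn x}\Big(\frac p2\arg\zeta(x)\Big)\,dx,
\qquad \zeta\in H^{p/2}.
$$
It need not be convex, but its positivity can be decided by a finite-dimensional test.

\begin{proposition}\label{main}
We have $J\geq0$ on $H^{p/2}$ iff
\begin{equation}\label{tri}
m_1h_{\eps_1}(\tau_1)+m_2h_{\eps_2}(\tau_2)+m_3h_{\eps_3}(\tau_3)\geq0
\end{equation}
for all triangular triples and all ordered signs.
\end{proposition}

The idea of the proof comes from the paper \cite{PZ} of Pflug and Zwonek on extremal discs in non-convex complex ellipsoids. They remove the Blaschke products, take roots of the remaining zero-free functions and arrive at a convex problem. We proceed in the same order. Since $J$ depends on $\arg\zeta$, the Blaschke product cannot simply be deleted, and we exchange it for the zero-free factor of de Leeuw and Rudin \cite{LR}. The root $\zeta^{p/2}$ is then the derivative of an immersion of the half-plane, and $J$ becomes an anisotropic perimeter. Estimating this perimeter reduces to a convex problem about shortest paths.

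Now let $a,b$ be functions on $\R$ equal to constants $a_\pm,b_\pm$ for $\pm x>0$, and let $-1<\beta<p-1$. Put $\kappa_+:=0$, $\kappa_-:=i\pi\beta/p$ and
$$
F_\pm(w):=|e^{w-\kappa_\pm}+e^{\kappa_\pm-w}|^p,\qquad
G_\pm(w):=|a_\pm e^{w-\kappa_\pm}+b_\pm e^{\kappa_\pm-w}|^p .
$$
We define
\begin{equation}\label{N}
N_{p,\beta}(a_-,b_-;a_+,b_+)^p:=\sup
\frac{m_1G_{\eps_1}(w_1)+m_2G_{\eps_2}(w_2)+m_3G_{\eps_3}(w_3)}
{m_1F_{\eps_1}(w_1)+m_2F_{\eps_2}(w_2)+m_3F_{\eps_3}(w_3)} .
\end{equation}
The supremum is taken over all ordered signs and all $w_1,w_2,w_3\in\C$ such that the numbers $\tau_j:=p\im w_j$ form a triangular triple, and the $m_j$ are given by \eqref{m}. The denominator is positive, because two consecutive signs agree and $0<\im(w_{j+1}-w_j)<\pi$.

\begin{theorem}\label{line}
The norm of $aP+bQ$ in $L^p(\R,|x|^\beta dx)$ equals $N_{p,\beta}(a_-,b_-;a_+,b_+)$.
\end{theorem}

By localization we get the essential norms.

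\begin{theorem}\label{circle}
Let $a,b$ be piecewise continuous functions on $\T$ with one-sided limits $a(t\pm)$, $b(t\pm)$, and let $\varrho$ be as in \eqref{weight}. Then in $L^p(\T,\varrho\,|d\lambda|)$
$$
\|aP+bQ\|_e=\sup_{t\in\T}N_{p,\beta(t)}\big(a(t-),b(t-);a(t+),b(t+)\big).
$$
\end{theorem}

For constant coefficients and no weight the signs play no role, and \eqref{N} becomes
\begin{equation}\label{N0}
N_p(a,b)^p:=\sup\frac{\sum_{j=1}^3m_j\,|ae^{w_j}+be^{-w_j}|^p}{\sum_{j=1}^3m_j\,|e^{w_j}+e^{-w_j}|^p}.
\end{equation}
Letting $\tau_3-\tau_1\to\pi$ we see that $N_p\geq M_p$. Parts (ii) and (iii) below show how general coefficients differ from those in Theorem \ref{known}.

\begin{corollary}\label{cor}
Let $a,b\in\C$.

\noindent{\rm(i)} The norm of $aP+bQ$ in $L^p(\R)$, its norm in $L^p(\T)$ and its essential norm in $L^p(\T)$ all equal $N_p(a,b)$.

\noindent{\rm(ii)} If $N_p(a,b)>M_p(a,b)$, then $aP+bQ$ attains its norm in $L^p(\R)$.

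\noindent{\rm(iii)} This case occurs: for every $c>0$
$$
\lim_{p\to\infty}N_p\Big(1+\frac cp,1\Big)=1+\frac c\pi>
\limsup_{p\to\infty}M_p\Big(1+\frac cp,1\Big).
$$
\end{corollary}

\subheading{2. Proof of Proposition \ref{main}}
Let $-\infty=x_0<x_1<\dots<x_{n-1}<x_n=+\infty$ and $\tau_1,\dots,\tau_n\in\R$. Assume that the numbers $\gamma_j:=(\tau_{j+1}-\tau_j)/\pi$ satisfy $\gamma_j<1$ and $\sum\gamma_j>1$. Then the Schwarz--Christoffel derivative
\begin{equation}\label{SC}
\Omega(z):=e^{i\tau_n}\prod_{j=1}^{n-1}(z-x_j)^{-\gamma_j}
\end{equation}
belongs to $H^1$, and its natural argument equals $\tau_j$ on $I_j:=(x_{j-1},x_j)$. Put $L_j:=\int_{I_j}|\Omega|\,dx$. As $\gamma_j=0$ is allowed, we may always arrange that $x_l=0$ for some $l$. Then
\begin{equation}\label{JSC}
J(\Omega^{2/p})=\sum_{j\leq l}L_jh_-(\tau_j)+\sum_{j>l}L_jh_+(\tau_j).
\end{equation}

We divide the proof into four lemmas. In the first one we remove the Blaschke product and take the root.

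\begin{lemma}\label{root}
If $J(\Omega^{2/p})\geq0$ for all $\Omega$ of the form \eqref{SC}, then $J\geq0$ on $H^{p/2}$.
\end{lemma}

\begin{proof}
The integrand of $J$ is continuous in $\zeta$ and is $O(|\zeta|^{p/2})$, so $J$ is continuous on $L^{p/2}$. By density it suffices to consider a rational $\zeta\not\equiv0$ with poles in the open lower half-plane and with $\zeta(z)=O(|z|^{-4})$ at infinity.

Write $\zeta=B\zeta_0$, where $B$ is a finite Blaschke product and $\zeta_0$ has no zeros in the upper half-plane. If $B$ is not constant, put
$$
\zeta_\lambda:=\bar\lambda\,(1+\lambda B)^2\zeta_0,\qquad\lambda\in\T .
$$
These functions have no zeros in the upper half-plane, and on $\R$ we have $\zeta_\lambda=|1+\lambda B|^2\zeta$. Since $|B|=1$ on $\R$,
$$
\int_\T J(\zeta_\lambda)\,|d\lambda|=J(\zeta)\int_\T|1+\lambda|^p\,|d\lambda| .
$$
So we may assume that $\zeta$ has no zeros in the upper half-plane. Passing to $\zeta(z+i\eps)$ we may also assume that it has none on $\R$.

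Now $\Omega_0:=\zeta^{p/2}$ is well defined and $|\Omega_0(x)|\leq\mathrm{const}\,(1+x^2)^{-1}$. Its argument is bounded, and the restriction $\tau$ of this argument to $\R$ is continuous and has limits at $\pm\infty$. Choose step functions $\tau^{(\nu)}$ with $\eps_\nu:=\sup|\tau^{(\nu)}-\tau|\to0$. Let $\eta_\nu$ be holomorphic, with $\re\eta_\nu(i)=0$ and with $\im\eta_\nu$ equal to the Poisson integral of $\tau^{(\nu)}-\tau$. Let $\omega$ be the harmonic measure at $i$. Since $|\im\eta_\nu|\leq\eps_\nu$, for large $\nu$ we have
$$
\cos(2\eps_\nu)\int|e^{\eta_\nu}|^2d\omega\leq\re e^{2\eta_\nu(i)}\leq1,
\qquad \int e^{\eta_\nu}d\omega=e^{\eta_\nu(i)}\to1 .
$$
Hence $e^{\eta_\nu}\to1$ in $L^2(\omega)$, and $\Omega_\nu:=\Omega_0e^{\eta_\nu}\to\Omega_0$ in $L^1(\R)$.

The argument of $\Omega_\nu$ is the Poisson integral of a step function. So $\Omega_\nu$ is a positive multiple of a product as in \eqref{SC}, and the conditions on the $\gamma_j$ follow from its integrability. Therefore $J(\zeta)=\lim J(\Omega_\nu^{2/p})\geq0$.
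\end{proof}

By a \emph{sinusoid} we mean a real solution of $\ell''+\ell=0$. A function $g:\R\to\R$ is \emph{trigonometrically convex} if
\begin{equation}\label{tc}
g(\sigma)\leq\lambda'g(s')+\lambda''g(s'')
\end{equation}
whenever $s'<\sigma<s''<s'+\pi$ and $e^{i\sigma}=\lambda'e^{is'}+\lambda''e^{is''}$ with $\lambda',\lambda''>0$. Such a $g$ is continuous, and $re^{i\theta}\mapsto rg(\theta)$ is convex on every closed sector of opening at most $\pi$. For smooth $g$ the condition means that $g''+g\geq0$ (see \cite{Le}).

\begin{lemma}\label{minor}
Assume \eqref{tri}. Then there are trigonometrically convex functions $g_\pm\leq h_\pm$ such that
\begin{equation}\label{cross}
g_-(\sigma)+g_+(\sigma+\pi)\geq0,\qquad\sigma\in\R .
\end{equation}
\end{lemma}

\begin{proof}
Letting $\tau_3-\tau_1\to\pi$ in \eqref{tri} we get
\begin{equation}\label{two}
h_\eps(s)+h_{\eps'}(s+\pi)\geq0\quad\text{for }(\eps,\eps')=(-,-),\,(-,+),\,(+,+).
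\end{equation}
By a \emph{chord} of a function $h$ over $\sigma$ we mean an interval $[s',s'']\ni\sigma$ with $0\leq s''-s'<\pi$, together with a sinusoid $\ell$ which equals $h$ at $s'$ and $s''$. Let $g_\pm(\sigma)$ be the infimum of $\ell(\sigma)$ over all chords of $h_\pm$ over $\sigma$. Clearly $g_\pm\leq h_\pm$.

We first prove \eqref{cross}. Let $([s',s''],\ell_-)$ be a chord of $h_-$ over $\sigma$, and let $([t',t''],\ell_+)$ be a chord of $h_+$ over $\sigma+\pi$. We claim that the sinusoid $\ell_-(s)+\ell_+(s+\pi)$ is non-negative on $[s',s'']\cap[t'-\pi,t''-\pi]$. This interval is shorter than $\pi$, so it suffices to consider its endpoints. For an endpoint $s$ there are three cases.
\begin{itemize}
\item If $s\in\{s',s''\}$ and $s+\pi\in\{t',t''\}$, we apply \eqref{two}.
\item If $s\in\{s',s''\}$ and $t'<s+\pi<t''$, then $(s,t',t'')$ is triangular. Since $\sum m_j\ell_+(\tau_j)=0$, condition \eqref{tri} with the signs $(-,+,+)$ gives $\ell_-(s)=h_-(s)\geq\ell_+(s)=-\ell_+(s+\pi)$.
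\item If $s'<s<s''$ and $s+\pi\in\{t',t''\}$, we argue in the same way with the triple $(s',s'',s+\pi)$ and the signs $(-,-,+)$.
\end{itemize}
This proves \eqref{cross} and also shows that $g_\pm$ are finite.

It remains to prove \eqref{tc}. We fix a sign and omit it from the notation. Let $s'<s<s''$ with $s-s'<\pi$ and $s''-s<\pi$. The \emph{tent} on $(s',s,s'')$ is the continuous function $q\geq0$ which vanishes outside $(s',s'')$, is a sinusoid on $[s',s]$ and on $[s,s'']$, and has $q(s)=\sin(s-s')\sin(s''-s)$. In the sense of distributions
\begin{equation}\label{tent}
q''+q=\sin(s''-s)\,\delta_{s'}-\sin(s''-s')\,\delta_s+\sin(s-s')\,\delta_{s''}.
\end{equation}
Let $\mathcal M(\sigma)$ be the set of finitely supported positive measures of the form $\mu=\delta_\sigma+k''+k$, where $k\geq0$ is continuous and has compact support. In the situation of \eqref{tc}, formula \eqref{tent} shows that $\lambda'\mathcal M(s')+\lambda''\mathcal M(s'')\subset\mathcal M(\sigma)$. So \eqref{tc} will follow from the equality
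\begin{equation}\label{env}
g(\sigma)=\inf\Big\{\int h\,d\mu:\ \mu\in\mathcal M(\sigma)\Big\}.
\end{equation}
The measures $\delta_\sigma$ and $\lambda'\delta_{s'}+\lambda''\delta_{s''}$ belong to $\mathcal M(\sigma)$ and give exactly the values of the chords at $\sigma$. We show that any $\mu\in\mathcal M(\sigma)$ can be changed into one of them without increasing $\int h\,d\mu$.

Suppose that $k(s)>0$ at an atom $s$ of $\mu$. Integration by parts gives
$$
0<k(s)+k(s+\pi)=\int_{(s,s+\pi)}\sin(t-s)\,d(\mu-\delta_\sigma)(t),
$$
so $\mu$ has an atom in $(s,s+\pi)$. Likewise it has one in $(s-\pi,s)$. Let $s'<s<s''$ be the atoms next to $s$, and let $q$ be the tent on $(s',s,s'')$.

If $\int h\,d(q''+q)<0$, then $s''-s'<\pi$ by \eqref{tri} and \eqref{two}. We replace $k$ by $k+cq$, where $c>0$ is chosen so that the atom at $s$ disappears.

If $\int h\,d(q''+q)\geq0$, we replace $k$ by $\tilde k:=k-cq$, with the largest $c\leq k(s)/q(s)$ for which the measure stays positive. The function $\tilde k$ is non-negative at $s',s,s''$ and satisfies $\tilde k''+\tilde k\leq0$ on $(s',s)$ and on $(s,s'')$. These intervals are shorter than $\pi$, so $\tilde k\geq0$.

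In both cases $\int h\,d\mu$ does not increase, no new atom appears, and the values of $k$ at the other atoms do not change. Moreover, either an atom disappears or $k(s)$ becomes $0$. So after finitely many steps $k$ vanishes at all atoms of $\mu$.

Then each component of $\{k>0\}$ not containing $\sigma$ is an interval $(s,s+\pi)$, and it contributes a positive multiple of $\delta_s+\delta_{s+\pi}$ to $\mu$. By \eqref{two} we may put $k=0$ there. What remains is either $k=0$, or a multiple of a tent on some $(s',\sigma,s'')$ with $k''+k=-\delta_\sigma$ on $(s',s'')$. In the first case $\mu=\delta_\sigma$. In the second case \eqref{tent} gives $s''-s'<\pi$ and $\mu=\lambda'\delta_{s'}+\lambda''\delta_{s''}$. This proves \eqref{env}.
\end{proof}

A primitive of \eqref{SC} need not be injective, so we work with polygons that may overlap themselves. A \emph{flat polygon} is an oriented closed topological disc $\Pi$ with a length metric and $n$ distinguished boundary points, called vertices. We require that $\Pi$ be locally isometric to the plane at interior points, to a closed half-plane at the boundary points other than vertices, and to a sector of some angle in $(0,\infty)$ at each vertex. Being simply connected, $\Pi$ has a developing map $D:\Pi\to\C$, which is an orientation preserving local isometry off the vertices. By the Gauss--Bonnet formula the angles add up to $(n-2)\pi$. In particular $n\geq3$ and some angle is less than $\pi$.

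A \emph{diagonal} is a segment in $\Pi$ which joins two vertices and otherwise lies in the interior. The next lemma is well known (cf. \cite{SW}), and we include its short proof.

\begin{lemma}\label{triang}
Every flat polygon can be cut by diagonals into Euclidean triangles.
\end{lemma}

\begin{proof}
A diagonal cuts $\Pi$ into two flat polygons with fewer vertices. So it suffices to show that $\Pi$ has a diagonal or is a triangle.

Let $V$ be a vertex with angle less than $\pi$, and let $V',V''$ be its neighbours. For $0<r\leq1$ let $\Delta_r$ be the triangle $D(V)D(V')D(V'')$ contracted by the factor $r$ towards $D(V)$. Call $r$ good if $D$ has a continuous right inverse $\iota$ on $\Delta_r$ which maps the two legs into the sides $VV'$, $VV''$ and all other points into the interior of $\Pi$. Small $r$ are good, and the good $r$ form an open subset of $(0,1]$. Let $r_0$ be their supremum. The map $\iota$ is Lipschitz, so it extends to $\Delta_{r_0}$.

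If $r_0$ is good, then $r_0=1$ and the image of the base is a diagonal. Otherwise the image of the open base meets $\partial\Pi$. If it contains a vertex $X$, then the image of $[D(V),D(X)]$ is a diagonal. If it contains no vertex, then it runs along a side near every point of contact, so it lies in $\partial\Pi$. Then the Jordan curve $\iota(\partial\Delta_{r_0})$ is the whole of $\partial\Pi$, and $\Pi$ is a triangle.
\end{proof}

Let $A\neq Z$ be two vertices of a flat polygon. We number the sides from $1$ to $n$ in the positive direction, starting at $A$. The sides $1,\dots,l$ leading from $A$ to $Z$ form the \emph{first chain}, and the others form the \emph{second chain}. Let $\alpha_j$ be the angle between the sides $j$ and $j+1$, and let $\alpha_0$ be the angle at $A$. We write the image of the $j$-th side under $D$ as the vector $L_je^{i\tau_j}$, with arguments chosen so that
\begin{equation}\label{lift}
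\tau_{j+1}-\tau_j=\pi-\alpha_j,\qquad j=1,\dots,n-1 .
\end{equation}
The formula for the sum of the angles gives $\tau_n-\pi=\tau_1+\alpha_0$.

The proof of the last lemma uses the known principle that a taut string minimizes all convex length functionals simultaneously (cf. \cite{HS}).

\begin{lemma}\label{string}
If $g_\pm$ are trigonometrically convex and satisfy \eqref{cross}, then
\begin{equation}\label{per}
\sum_{j\leq l}L_jg_-(\tau_j)+\sum_{j>l}L_jg_+(\tau_j)\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
After convolution with a non-negative mollifier we may assume that $g_\pm$ are smooth. We fix a triangulation as in Lemma \ref{triang} and use induction on $n$.

Suppose that a vertex other than $A$ and $Z$ lies on no diagonal. The two sides $j$, $j+1$ meeting there belong to one triangle and to one chain. Replace them by the third side $Le^{i\tau}=L_je^{i\tau_j}+L_{j+1}e^{i\tau_{j+1}}$, where $\tau_j<\tau<\tau_{j+1}$. By \eqref{tc} the sum \eqref{per} does not increase. The other two angles of the triangle are $\tau-\tau_j$ and $\tau_{j+1}-\tau$, so \eqref{lift} persists. For $n>3$ we conclude by induction. For $n=3$ we are left with a positive multiple of $g_-(\sigma)+g_+(\sigma+\pi)$, which is non-negative.

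So assume that every vertex other than $A$ and $Z$ lies on a diagonal. Then the dual tree of the triangulation has only two leaves. Hence the triangles form a row $\Delta_0\ni A,\ \Delta_1,\ \dots,\ \Delta_r\ni Z$. The diagonal $d_i:=\Delta_{i-1}\cap\Delta_i$ separates $A$ from $Z$, and we orient it from the first chain to the second.

For $y\in[0,1]^r$ let $X_i$ be the point of $d_i$ at distance $y_i|d_i|$ from its initial point. Put $X_0:=A$, $X_{r+1}:=Z$ and
$$
v_i:=D(X_{i+1})-D(X_i),\qquad i=0,\dots,r .
$$
These vectors depend affinely on $y$. For $y\in(0,1)^r$ they do not vanish, and both $v_{i-1}$ and $v_i$ point to the right of $d_i$. So we may successively choose arguments $\theta_i$ of $v_i$ and $\varphi_i$ of $d_i$ such that
\begin{equation}\label{theta}
\tau_1<\theta_0<\tau_1+\alpha_0,\qquad
\theta_{i-1},\theta_i\in(\varphi_i-\pi,\varphi_i),\quad i=1,\dots,r .
\end{equation}
By continuity the $\varphi_i$ do not depend on $y$. For a smooth trigonometrically convex $g$ put
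$$
E_g(y):=\sum_{i=0}^r|v_i|\,g(\theta_i).
$$
Each $\theta_i$ stays in a fixed interval of length $\pi$. Therefore $E_g$ is convex and extends continuously to $[0,1]^r$.

Let us identify $E_g$ at two corners of the cube. For $y=(0,\dots,0)$ the non-zero $v_i$ are the sides of the first chain, and $\theta_0=\tau_1$. Let $d_i,\dots,d_{i'}$ be the diagonals issuing from an inner vertex of this chain. The triangles meeting at this vertex have there the angles
$$
\theta_{i-1}+\pi-\varphi_i,\quad\varphi_i-\varphi_{i+1},\quad\dots,\quad
\varphi_{i'-1}-\varphi_{i'},\quad\varphi_{i'}-\theta_{i'} .
$$
Indeed, this is clear modulo $2\pi$, and by \eqref{theta} all these numbers lie in $[-\pi,\pi]$. So the total angle at the vertex is $\pi-(\theta_{i'}-\theta_{i-1})$. In view of \eqref{lift}, the arguments of the non-zero $v_i$ are $\tau_1,\dots,\tau_l$. For $y=(1,\dots,1)$ we have $\theta_0=\tau_1+\alpha_0=\tau_n-\pi$, and the symmetric argument gives $\tau_n-\pi,\dots,\tau_{l+1}-\pi$. Thus, with $\tilde g(\theta):=g_+(\theta+\pi)$, the sum in \eqref{per} equals
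$$
E_{g_-}(0,\dots,0)+E_{\tilde g}(1,\dots,1).
$$

The derivative of $re^{i\theta}\mapsto rg(\theta)$ in the direction $e^{i\varphi}$ is $g(\theta)\cos(\varphi-\theta)+g'(\theta)\sin(\varphi-\theta)$. Hence on $(0,1)^r$
$$
\frac{\partial E_g}{\partial y_i}
=|d_i|\int_{\theta_i}^{\theta_{i-1}}(g''+g)(\theta)\,\sin(\varphi_i-\theta)\,d\theta .
$$
By \eqref{theta} this derivative vanishes or has the sign of $\theta_{i-1}-\theta_i$. For $g\equiv1$ it has exactly this sign.

Let $y^*$ minimize the Euclidean length $E_1$ on $[\eps,1-\eps]^r$, where $0<\eps<\frac12$. By what we have just seen, $y^*$ satisfies the first order conditions for a minimum of every $E_g$ on this cube. By convexity it minimizes every $E_g$ there. Using \eqref{cross} we obtain
$$
E_{g_-}(\eps,\dots,\eps)+E_{\tilde g}(1-\eps,\dots,1-\eps)\geq E_{g_-+\tilde g}(y^*)\geq0 .
$$
It remains to let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
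Assume \eqref{tri}, and take $\Omega$ as in \eqref{SC} with $x_l=0$. The closed upper half-plane, including $\infty$, with the metric $|\Omega||dz|$ is a flat polygon whose developing map is a primitive of $\Omega$. Its angle at $x_j$ is $\pi(1-\gamma_j)$, and its angle at $\infty$ is $\pi(\sum\gamma_j-1)$. For $A=\infty$ and $Z=0$ the numbers $L_j,\tau_j$ in \eqref{JSC} describe its sides and satisfy \eqref{lift}. So Lemmas \ref{minor} and \ref{string} give $J(\Omega^{2/p})\geq0$, and Lemma \ref{root} gives $J\geq0$.

Conversely, take a triangular triple and the function \eqref{SC} with $n=3$ and $x_2=x_1+1$. We have $\sum L_je^{i\tau_j}=\int_\R\Omega\,dx=0$, and hence
\begin{equation}\label{Lm}
(L_1,L_2,L_3)=L\cdot(m_1,m_2,m_3),
\end{equation}
where $L>0$ does not depend on $x_1$. The inequality $J(\Omega^{2/p})\geq0$ yields \eqref{tri} for the four ordered triples of signs if we take, respectively,
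\begin{equation}\label{four}
x_1\to-\infty,\qquad x_1=-1,\qquad x_1=0,\qquad x_1\to+\infty .
\end{equation}
This completes the proof.
\end{proof}

\subheading{3. Proofs of Theorems \ref{line} and \ref{circle}}
Every $f\in L^p(\R,|x|^\beta dx)$ has a unique representation
\begin{equation}\label{f}
f=x^{-\beta/p}\Phi+\overline{x^{-\beta/p}\Psi},\qquad\Phi,\Psi\in H^p,
\end{equation}
and the two summands are $Pf$ and $Qf$. If $\Phi(x)=\rho e^{w}$ and $\overline{\Psi(x)}=\rho e^{-w}$ for some $\rho,w\in\C$, then
\begin{equation}\label{point}
|x|^\beta|f(x)|^p=|\rho|^pF_{\sgn x}(w),\qquad
|x|^\beta|(aP+bQ)f(x)|^p=|\rho|^pG_{\sgn x}(w).
\end{equation}
As in \cite{HV}, we shall estimate these quantities by functions of the product $\Phi\Psi$.

\begin{proof}[Proof of Theorem \ref{line}]
Put $N:=N_{p,\beta}(a_-,b_-;a_+,b_+)$. Taking equal signs and letting $\re w_1=\re w_2=\re w_3\to\pm\infty$ in \eqref{N}, we see that $N\geq|a_\pm|,|b_\pm|$. Let $C>N$. Then $C^pF_\pm(w)-G_\pm(w)\to+\infty$ uniformly as $|\re w|\to\infty$. Therefore the functions
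\begin{equation}\label{h}
h_\pm(\tau):=\min_{s\in\R}\,\big(C^pF_\pm-G_\pm\big)(s+i\tau/p)
\end{equation}
are continuous and $\pi p$-periodic. They satisfy \eqref{tri} by the definition of $N$.

Take $f$ as in \eqref{f} and put $\zeta:=\Phi\Psi\in H^{p/2}$. If $\zeta(x)\neq0$, then \eqref{point} applies with $|\rho|^2=|\zeta(x)|$ and $2\im w\equiv\arg\zeta(x)\pmod{2\pi}$. If $\zeta(x)=0$, then $|(aP+bQ)f(x)|\leq C|f(x)|$. So Proposition \ref{main} gives
$$
C^p\|f\|^p-\|(aP+bQ)f\|^p\geq J(\zeta)\geq0 .
$$
Hence $\|aP+bQ\|\leq N$.

For the opposite inequality take $w_1,w_2,w_3$ as in \eqref{N}, and let $x_2=x_1+1$. Put $c_j:=i(w_{j+1}-w_j)/\pi$ and
\begin{equation}\label{test}
\Phi(z):=e^{w_3}(z-x_1)^{c_1}(z-x_2)^{c_2},\qquad
\Psi(z):=e^{-\bar w_3}(z-x_1)^{\bar c_1}(z-x_2)^{\bar c_2}.
\end{equation}
Since $p\re c_j=-\gamma_j$, both functions belong to $H^p$. On $I_j$ we have $\Phi=\rho e^{w_j}$ and $\bar\Psi=\rho e^{-w_j}$, where $\rho:=|x-x_1|^{c_1}|x-x_2|^{c_2}$ and $|\rho|^p=|\Omega|$. Define $f$ by \eqref{f}. By \eqref{point} and \eqref{Lm}, for the four choices \eqref{four} the quotient $\|(aP+bQ)f\|^p/\|f\|^p$ equals, or tends to, the quotient in \eqref{N} with the corresponding signs. Hence $\|aP+bQ\|\geq N$.
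\end{proof}

The passage to the circle is the usual localization argument (cf. \cite{GK2}, \cite{K}).

\begin{proof}[Proof of Theorem \ref{circle}]
Put $T:=aP+bQ$, and denote by $N(t)$ the number under the supremum. We claim that, as an open arc $V\ni t$ shrinks to $t$,
\begin{equation}\label{loc}
\|1_VT1_V\|\longrightarrow N(t).
\end{equation}
Let $\lambda(x):=t\frac{1+ix}{1-ix}$. The map $f\mapsto f(\lambda(x))/(1-ix)$ intertwines the operators $S$ on $\T$ and on $\R$. It is an isometry onto $L^p(\R,|x|^{\beta(t)}u(x)\,dx)$, where $u$ is continuous and positive near $0$. Let $T_0$ be the operator in $L^p(\R,|x|^{\beta(t)}dx)$ with the coefficients $a(t\pm)$, $b(t\pm)$ for $\pm x>0$. Then $\|1_VT1_V\|-\|1_WT_01_W\|\to0$, where $W:=\lambda^{-1}(V)$. Since $T_0$ commutes with dilations, $\|1_WT_01_W\|=\|T_0\|$ for every neighbourhood $W$ of $0$. So \eqref{loc} follows from Theorem \ref{line}.

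If $K$ is compact, then $\|1_VK1_V\|\to0$. Hence $\|T+K\|\geq N(t)$ for every $t$.

Conversely, let $C>\sup N(t)$. By \eqref{loc} we may cover $\T$ by finitely many open arcs $V_j$ with $\|1_{V_j}T1_{V_j}\|\leq C$. Let $(\chi_j)$ be a continuous partition of unity subordinate to this covering, and put
$$
T':=\sum_j\chi_j^{1-1/p}\,T\,\chi_j^{1/p}.
$$
Then $T-T'$ is compact. H\"older's inequality gives $|T'f|^p\leq\sum_j1_{V_j}|T(\chi_j^{1/p}f)|^p$, so
$$
\|T'f\|^p\leq C^p\sum_j\|\chi_j^{1/p}f\|^p=C^p\|f\|^p .
$$
Thus $\|T\|_e\leq C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) By Theorems \ref{line} and \ref{circle} we only have to show that the norm on $\T$ does not exceed the essential norm. The isometries $f\mapsto\lambda^nf(\lambda^{2n})$, $n\geq1$, commute with $P$ and $Q$ and tend weakly to $0$. Hence $\|aP+bQ+K\|\geq\|aP+bQ\|$ for every compact $K$.

(ii) Put $N:=N_p(a,b)$, so that $N>M_p(a,b)\geq|a|,|b|$. For $C$ near $N$ let $h_C$ be the function \eqref{h}. It is jointly continuous in $(C,\tau)$. Since the minimum in \eqref{h} is attained and $N>M_p(a,b)$, we have
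\begin{equation}\label{strict}
h_N(\tau)+h_N(\tau+\pi)>0,\qquad\tau\in\R .
\end{equation}
For every $C<N$ near $N$ there is a triangular triple with $0\leq\tau_1\leq\pi p$ and $\sum m_jh_C(\tau_j)<0$. We rescale the $m_j$ so that their sum is $1$, let $C\to N$ and pass to a convergent subsequence. In the limit $\sum m_je^{i\tau_j}=0$ and $\sum m_jh_N(\tau_j)\leq0$.

If the limit triple were not triangular, two of the $\tau_j$ would differ by $\pi$. Then $\sum m_j\delta_{\tau_j}$ would be a positive combination of measures $\delta_\tau+\delta_{\tau+\pi}$, contrary to \eqref{strict}. So the supremum in \eqref{N0} is attained, and \eqref{test} gives an extremal function $f=\Phi+\bar\Psi$.

(iii) Let $a=1+c/p$, $b=1$ and $w=i\pi/2+z/p$. Put
$$
\phi_p(z):=\frac p2|e^w+e^{-w}|=\Big|p\sinh\frac zp\Big|,\qquad
\psi_p(z):=\frac p2|ae^w+be^{-w}|=\Big|p\sinh\frac zp+\frac c2e^{z/p}\Big| .
$$
As $p\to\infty$, these functions tend locally uniformly to $|z|$ and $|z+c/2|$. We use \eqref{N0} with $z_1=-i(\frac\pi2+\eps)$, $z_2=\frac\pi2$ and $z_3=i(\frac\pi2+\eps)$, where $\eps>0$ is small. The $m_j$ do not depend on $p$, so
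$$
\liminf_{p\to\infty}N_p(a,b)\geq\frac{\max_j|z_j+c/2|}{\max_j|z_j|}\geq\frac{\pi+c}{\pi+2\eps}.
$$
On the other hand, (i) and Theorem \ref{known} give $N_p(a,b)\leq1+c/(p\sin\frac\pi p)$. This proves the equality in (iii).

Suppose that the inequality in (iii) fails. Then, along a sequence $p\to\infty$, there are points $z_p,z_p'$ with $|\im(z_p-z_p')|=\pi$ and
$$
\frac{\psi_p(z_p)}{\max\{\phi_p(z_p),\phi_p(z_p')\}}\longrightarrow1+\frac c\pi .
$$
By periodicity we may assume that $|\im z_p|\leq\pi p/2$. We have
$$
\frac{\psi_p(z)}{\phi_p(z)}=\Big|1+\frac c{p(1-e^{-2z/p})}\Big|,
$$
so $p\,|1-e^{-2z_p/p}|$ is bounded, and hence so is $z_p$. Then $|\re z_p'|\leq\phi_p(z_p')\leq\psi_p(z_p)$ is bounded as well. In the limit we get points $z,z'$ with $|\im(z-z')|=\pi$ and
$$
|z+c/2|=(1+c/\pi)R,\qquad R:=\max\{|z|,|z'|\}\geq\pi/2 .
$$
Since $|z+c/2|\leq R+c/2$, we must have $R=\pi/2$, and so $z=\pm i\pi/2$. But then $|z+c/2|<(\pi+c)/2$, a contradiction.
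\end{proof}

\end{document}
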